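# Decomposing the mapping class group representation on L² of a compact character variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goldman asked for the decomposition into irreducibles of the unitary representation of the mapping class group on $L^2(\mathrm{Hom}(\pi_1\Sigma,G)/G)$, for $G$ compact. We solve this problem for every closed surface of genus at least 3 and every simply connected compact simple group $G$. The decomposition is finite and explicit. For $SU(2)$ there are exactly two constituents besides the constants. In the same range we prove Goldman's conjecture on invariant differential forms and Andersen's conjecture on invariant differential operators. The method adapts Jones's use of weak operator limits for Thompson's group.

## 1. Introduction

Let $\Sigma$ be a closed oriented surface of genus $g\ge3$, with fundamental group $\pi$ and mapping class group $\Gamma$. Let $G$ be a compact, connected, simply connected Lie group with simple Lie algebra $\mathfrak g$, rank $r$ and centre $Z$.

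Put $\bar X=\mathrm{Hom}(\pi,G)/G$, and let $X\subset\bar X$ consist of the representations with centralizer $Z$. The set $X$ is open and dense. It is a connected real-analytic manifold with a $\Gamma$-invariant symplectic form $\omega$ of finite volume [G1, Hu, Ra]. Let $\mu$ be the normalized volume. Then $\Gamma$ acts unitarily on $L^2(X)=\mathbb C\oplus L^2_0(X)$ by $U_hf=f\circ h^{-1}$.

> **Problem** (Goldman [G4, Problem 2.4]). Decompose $L^2_0(X)$ into irreducible representations of $\Gamma$.

### Previous results

Goldman [G3] for $SU(2)$, and Pickrell–Xia [PX] for all connected compact groups, proved ergodicity and weak mixing. Thus $L_0^2(X)$ has no nonzero finite-dimensional subrepresentation. Ergodicity was later extended to the Johnson subgroup for $SU(2)$ by Funar–Marché [FuM], and to the Torelli group by Bouilly [Bo]. Goldman [G5] showed that $L^2_0(X)$ is reducible for $SU(n)$.

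To my knowledge, no irreducible subrepresentation of $L_0^2(X)$ was known for any of these $G$, and it was not known whether the decomposition is discrete.

### New results

The finite group
$$W=\mathrm{Hom}(\pi,Z)\rtimes\mathrm{Out}(G)$$
acts on $(X,\mu)$ by $(z,\sigma)x=z\cdot(\sigma\circ x)$. The group $\Gamma$ normalizes this action, acting naturally on $\mathrm{Hom}(\pi,Z)$ and trivially on $\mathrm{Out}(G)$.

Call a subgroup $\Lambda\le\Gamma$ *twist-rich* if it contains a nonzero power of every Dehn twist. Every finite-index subgroup is twist-rich.

**Theorem A.** *If $\Lambda$ is twist-rich, the commutant of $\Lambda$ on $L^2_0(X)$ is $\mathbb C[W]^\Lambda$, the algebra of $\Lambda$-invariants in the group algebra of $W$. This algebra acts faithfully.*

Let $\mathcal O$ be the finite set of $\Gamma$-orbits of characters of $\mathrm{Hom}(\pi,Z)$. For $o\in\mathcal O$, let $\mathcal H_o\subset L^2_0(X)$ be the sum of the corresponding eigenspaces. For an irreducible representation $\varrho$ of the stabilizer $\mathrm{Out}(G)_o$, let $\mathcal H_{o,\varrho}$ be its multiplicity space in $\mathcal H_o$.

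**Corollary B.** *In the finite decomposition*
$$L^2_0(X)=\bigoplus_{o,\varrho}\varrho\otimes\mathcal H_{o,\varrho},$$
*each $\mathcal H_{o,\varrho}$ is a nonzero irreducible representation of $\Gamma$. Two of them are equivalent exactly when their labels are conjugate under $\mathrm{Out}(G)$.*

If $Z$ is cyclic, which excludes only $\mathrm{Spin}(4m)$, the orbits are labelled by the order of the character, a divisor of $|Z|$. The decomposition is then multiplicity free:

| $G$ | Number of constituents of $L^2_0(X)$ |
|---|---|
| $G_2,\ F_4,\ E_8$ | 1 |
| $SU(2),\ \mathrm{Spin}(2m+1),\ Sp(m),\ E_7$ | 2 |
| $E_6$ | 4 |
| $\mathrm{Spin}(4m+2)$ | 6 |
| $SU(n),\ n\ge3$ | twice the number of divisors of $n$ |

Each constituent is generated by any one of its nonzero vectors, which yields geometric descriptions. For $SU(2)$, one constituent is the closed span of the traces of nonseparating simple curves, the subspace studied in [G5]. The other is the closed span of the traces of separating simple curves, with their means subtracted.

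We also prove Conjectures 2.2 and 2.3 of [G4] for these $\Sigma$ and $G$. The second is due to Andersen.

**Theorem C.** *Every $\Gamma$-invariant measurable differential form on $X$ is a.e. a polynomial in $\omega$ with constant coefficients. Every differential operator on $C^\infty(X)$ commuting with $\Gamma$ is a scalar.*

Genus 2, and groups that are not simple or not simply connected, are not treated here.

### Method

Jones [J] proved irreducibility and inequivalence for representations of Thompson's group $F$ by computing weak operator limits, with which every intertwiner must commute. He used the powers of a generator, and also the conjugates of an element by those powers. Aiello [Ai] has recently taken this further for $F$.

We use conjugates $\tau^{-j}h_n\tau^j$ by powers of a Dehn twist, where $h_n$ tends to the identity near the trivial representation. Conjugation magnifies the displacement of $h_n$. For a suitable range of $j$, the averaged weak limit fixes every function supported in one region, while its fixed vectors are flow-invariant in another (§4). This forces an intertwiner to have a constant kernel on a rectangle in $X\times X$ (§5). Translates of that rectangle cover essentially everything except the graph of $W$ (§6).

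The passage from twists to flows comes from [G3, PX]. The commutator construction of $h_n$ is due to Ghys [Gh], and was applied to character varieties by Rebelo–Roeder [RR]. Taylor expansions of traces at the trivial representation were used in [FuM].

Throughout, $\Lambda$ is a fixed twist-rich subgroup.

## 2. Twists

A *curve* is an isotopy class of oriented essential simple closed curves. Fix an invariant inner product on $\mathfrak g$, a maximal torus $T$ with Lie algebra $\mathfrak t$, and an alcove. Write $\mathfrak g^b$ for the fixed space of $\mathrm{Ad}\,b$. The element $b$ is *regular* if $\dim\mathfrak g^b=r$.

We recall Goldman's twist construction [G1, G2]. For a curve $\gamma$, let $\theta_\gamma(x)$ be the point of the closed alcove whose exponential is conjugate to $x(\gamma)$. The map $\theta_\gamma$ is continuous on $\bar X$, and analytic on the open set $X_\gamma\subset X$ where $x(\gamma)$ is regular.

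Cutting the flat bundle along $\gamma$ and regluing defines an analytic Hamiltonian $T$-action on $X_\gamma$ with moment map $\theta_\gamma$. With suitable sign conventions, the Dehn twist acts by
$$\tau_\gamma x=\exp(\theta_\gamma(x))\cdot x. \tag{1}$$

Poincaré duality identifies $T_xX$ with the twisted homology $H_1(\Sigma;\mathfrak g_x)$, and $\omega$ with the intersection form. The infinitesimal action $\xi_\gamma:\mathfrak t\to T_xX$ sends $u$ to the cycle $\gamma\otimes u$, and
$$\omega(\xi_\gamma u,v)=\langle u,d\theta_\gamma v\rangle. \tag{2}$$
Put
$$V_\gamma(x)=\xi_\gamma(\mathfrak t),\qquad N_\gamma(x)=\xi_\gamma\circ d\theta_\gamma\in\mathfrak{sp}(T_xX).$$
Then $N_\gamma^2=0$, and (2) gives $\operatorname{im}N_\gamma=V_\gamma$. Differentiating the $n$-th iterate of (1) gives
$$d(\tau_\gamma^n)_x=d(t_n)_x\circ(1+nN_\gamma(x)), \tag{3}$$
where $t_n=\exp(n\theta_\gamma(x))$ acts as a fixed element of $T$.

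Let $\tilde X\subset\mathrm{Hom}(\pi,G)$ be the preimage of $X$. It is a connected analytic manifold, and we give it the smooth measure class.

**Lemma 1.** *Let $F\subset\Sigma$ have one boundary component and genus $g'<g$. The restriction map $\tilde X\to\mathrm{Hom}(\pi_1F,G)=G^{2g'}$ pulls null sets back to null sets. So does $x\mapsto x(\gamma)$, for every curve $\gamma$.*

*Proof.* Every element of $G$ is a commutator (Gotô's theorem), so restriction is onto from $\mathrm{Hom}(\pi,G)$. The image of $\tilde X$ is therefore dense. It is semialgebraic, so it has interior. By Sard's theorem the map is a submersion somewhere, and by analyticity it is one almost everywhere. The same argument applies to $x\mapsto x(\gamma)$, which is also onto from $\mathrm{Hom}(\pi,G)$. ∎

**Lemma 2.** *$\Lambda$ is ergodic on $X\times X$, and hence on $X$.*

*Proof.* The theorem of Pickrell–Xia [PX, Corollary 0.2], applied to $G\times G$, says that $\Gamma$ is ergodic on $X\times X$. By Lemma 1, $\theta_\gamma$ has an absolutely continuous law. Fourier expansion for the $T\times T$-action and (1) then show that an $L^2$ function invariant under $\tau_\gamma^p$, with $p\ne0$, is $T\times T$-invariant. It is therefore $\tau_\gamma$-invariant. Dehn twists generate $\Gamma$. ∎

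**Lemma 3.** *Let $D(x,y)$ be a measurable $\Lambda$-equivariant field on $X\times X$ of subspaces of $T_xX$, or of tensors on $T_xX$. Almost everywhere, every $N_\gamma(x)$ preserves the subspace, or annihilates the tensor.*

*Proof.* Let $\tau=\tau_\gamma^p\in\Lambda$. Apply Poincaré recurrence to the measure-preserving map
$$(x,y,t)\mapsto(\tau x,\tau y,t\exp(p\theta_\gamma(x))).$$
For a.e. $(x,y)$ it gives $n_j\to\infty$ with $\exp(n_jp\theta_\gamma(x))\to1$ and $D(\tau^{n_j}x,\tau^{n_j}y)\to D(x,y)$. By (3),
$$(1+n_jpN_\gamma)D\to D.$$
If $D$ is a subspace and $v\in D$, the vectors $v/(n_jp)+N_\gamma v$ lie in the spaces on the left, so $N_\gamma v\in D$. If $D$ is a tensor, $s\mapsto\exp(sN_\gamma)D$ is a polynomial that is bounded along an unbounded sequence, so it is constant. ∎

## 3. Twist directions determine the representation

The next lemma is a form of [PX, Lemma 2.1.34]. We give an independent proof, using a principal nilpotent element as in the Mishchenko–Fomenko argument-shift method.

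**Lemma 4.** *For a.e. $b\in G$, the spaces $\mathfrak g^{tb}$, with $t\in T$ and $tb$ regular, span a space of dimension at least $\dim\mathfrak g-r$.*

*Proof.* For $Y\in\mathfrak g_{\mathbb C}$, with root components $Y_\alpha$, let $\mathcal U(Y)$ be the sum of the centralizers of the regular elements of $Y+\mathfrak t_{\mathbb C}$. Let $t,u\in\mathfrak t_{\mathbb C}$ with $t$ regular. For small $s$, the centralizer of $t+sY$ contains a vector, analytic in $s$, of the form
$$u+s\sum_{\alpha>0}\frac{\alpha(u)}{\alpha(t)}(Y_\alpha+Y_{-\alpha})+O(s^2).$$
Its Taylor coefficients lie in $\mathcal U(Y)$. The functions $\alpha(u)/\alpha(t)$, for $\alpha>0$, are linearly independent. Hence
$$Y_\alpha+Y_{-\alpha}\in\mathcal U(Y)\qquad(\alpha>0). \tag{4}$$

Let $(e^+,e^0,e^-)$ be a principal $\mathfrak{sl}_2$-triple, with $e^+$ the sum of the simple root vectors and $e^0\in\mathfrak t_{\mathbb C}$. The element $e^0-2se^+=\exp(s\,\mathrm{ad}\,e^+)e^0$ has centralizer $\exp(s\,\mathrm{ad}\,e^+)\mathfrak t_{\mathbb C}$. So $\mathcal U(e^+)$ contains $\sum_j(\mathrm{ad}\,e^+)^j\mathfrak t_{\mathbb C}$, which by $\mathfrak{sl}_2$-theory is the Borel subalgebra $\mathfrak b$.

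Now take $Y=e^++\varepsilon\sum e_{-\alpha}$, where the sum is over the non-simple positive roots and the $e_{-\alpha}$ are root vectors. For $\varepsilon\ne0$, (4) shows that $\mathcal U(Y)$ contains these $e_{-\alpha}$. By continuity of regular centralizers, it also contains vectors converging to a basis of $\mathfrak b$ as $\varepsilon\to0$. So $\dim\mathcal U(Y)\ge\dim\mathfrak g-r$ for small $\varepsilon\neq0$.

This inequality is witnessed by finitely many regular elements $Y+t_j$, and the condition on $(Y,(t_j))$ is Zariski open. It therefore holds for some $Y\in\mathfrak g$ and $t_j\in\mathfrak t$. For small real $s\ne0$, the elements $b=\exp sY$ and $\exp st_j$ then witness the conclusion of the lemma. With these torus elements fixed, the condition on $b$ is Zariski open. ∎

View $\Sigma$ minus an open disc as a disc with $2g$ bands, whose feet occur in the cyclic order
$$1^+,\dots,(2g)^+,1^-,\dots,(2g)^-.$$
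The core loops $c_i$ generate $\pi$ and cross pairwise once. Let $F_I$ be the disc together with the bands indexed by $I$. If $|I|$ is even, $F_I$ has genus $|I|/2$ and one boundary component. If $C_i$ is the adjoint holonomy along $c_i$, then
$$H_I:=H_1(F_I;\mathfrak g_x)=\Big\{(u_i)\in\mathfrak g^I:\ \sum_i(C_i-1)u_i=0\Big\}.$$

**Lemma 5.** *Almost every $x$ has the following properties. We call such $x$ generic.*

1. *For every curve $\gamma$, the element $x(\gamma)$ generates a dense subgroup of a maximal torus.*
2. *For every one-holed torus $F\subset\Sigma$, the group $x(\pi_1F)$ is dense in $G$.*
3. *For $|I|\ge2$, the space $H_I$ is the sum of the $H_{\{i,j\}}$ with $i,j\in I$.*
4. *If $F$ is $\Sigma$, or a $\Gamma$-translate of some $F_I$ with $|I|\ge2$, then $H_1(F;\mathfrak g_x)$ is spanned by cycles supported on curves in $F$.*

*Proof.* Properties 1 and 2 follow from Lemma 1 and the standard facts about a Haar-random element and a Haar-random pair in $G$.

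For 3, let $\mathfrak t_i$ be the fixed space of $C_i$. Almost every triple of Cartan subalgebras is linearly independent. Indeed, the condition is Zariski open, and for small $s\neq 0$ it holds for $\mathfrak t_{\mathbb C}$ and the two spaces $\exp(s\,\mathrm{ad}\,e^\pm)\mathfrak t_{\mathbb C}$. By Lemma 1, for a.e. $x$ and distinct $i,j,k$ we therefore have
$$\mathfrak t_k^\perp=(\mathfrak t_k^\perp\cap\mathfrak t_i^\perp)+(\mathfrak t_k^\perp\cap\mathfrak t_j^\perp).$$
Since $\mathfrak t_i^\perp=(C_i-1)\mathfrak g$, we can remove the coordinate $u_k$ of any cycle by subtracting elements of $H_{\{i,k\}}$ and $H_{\{j,k\}}$. Induction gives 3.

For 4, note that $H_{\{1,\dots,2g\}}$ surjects onto $H_1(\Sigma;\mathfrak g_x)$. By 3 and the countability of $\Gamma$, it suffices to treat $H_{\{1,2\}}$. By 2, this space has dimension $\dim\mathfrak g$. The kernel of the coordinate $u_2$ has dimension $r$ and consists of the cycles on $c_1$.

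The simple curves $\tau_{c_1}^n c_2$ carry cycles whose $u_2$-coordinates fill the fixed spaces of the operators $C_1^nC_2$, $n\in\mathbb Z$. By property 1 and Lemmas 1 and 4, these fixed spaces a.e. span a space of dimension at least $\dim\mathfrak g-r$. This proves 4. ∎

The group $W$ acts freely at generic points. For suppose $z\cdot(\sigma\circ x)=x$ as representations, with $\sigma\in\mathrm{Aut}(G)$. By density $\sigma$ is trivial on $G/Z$, so $\sigma=1$ and $z=1$.

**Proposition 6.** *Let $x,y$ be generic, and let $L:T_xX\to T_yX$ be linear with $L V_\gamma(x)\subset V_\gamma(y)$ for every curve $\gamma$. Then $L$ is induced by a $\pi$-equivariant linear map $\ell:\mathfrak g_x\to\mathfrak g_y$.*

*Proof.* Let $F=F_I$ with $|I|=4$. Since $g\ge3$, the complement of $F$ contains a one-holed torus. Hence
$$H_2(\Sigma,F;\mathfrak g_x)\cong H^0(\Sigma\smallsetminus F;\mathfrak g_x)=0,$$
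and $H_I(x)$ embeds in $T_xX$. The same holds for $y$. By Lemma 5(4), $L$ maps $H_I(x)$ into $H_I(y)$.

Let $a$ be a nonseparating properly embedded arc in $F$. Intersection with $a$ defines a $\mathfrak g$-valued *flux* on $H_I$, whose kernel is the image of $H_1(F\smallsetminus a)$. By the classification of surfaces, $F$ cut along $a$ is a $\Gamma$-translate of $F_{\{1,2,3\}}$. So the kernel is the sum of the $V_\gamma$ with $\gamma\subset F\smallsetminus a$. Thus $L$ maps cycles with zero flux through $a$ to cycles with zero flux through $a$.

Trivialize the coefficients over the central disc. For each of the eight feet $p$, let $\phi_p$ be the outward flux through $p$. Thus $\phi_{i^+}=u_i$ and $\phi_{i^-}=-C_iu_i$. If $p$ and $q$ belong to different bands, then $(\phi_p,\phi_q):H_I\to\mathfrak g^2$ is onto, because the other two bands $k,l$ satisfy $(C_k-1)\mathfrak g+(C_l-1)\mathfrak g=\mathfrak g$. In particular, there are unique linear maps $\ell_p$ with
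$$\phi_p^y\circ L=\ell_p\circ\phi_p^x.$$

Adjacent feet $p,q$ belong to different bands. The arc in the disc cutting off these two feet is nonseparating, since a core loop crosses it once. Its flux is $\phi_p+\phi_q$. Applying $L$ to a cycle with $(\phi_p,\phi_q)=(v,-v)$ gives $\ell_pv=\ell_qv$. So all eight maps are equal to one map $\ell_I$. Comparing the two feet of band $i$ gives $\ell_IC_i(x)=C_i(y)\ell_I$.

If $I$ and $I'$ share three indices, each coordinate is onto on $H_{I\cap I'}$, so $\ell_I=\ell_{I'}$. Hence $\ell=\ell_I$ is independent of $I$, and it intertwines all the $C_i$. The spaces $H_I(x)$ span $T_xX$, so $\ell$ induces $L$. ∎

**Corollary 7.** *Let $x,y$ be generic.*

(a) *The operators $N_\gamma(x)$ act irreducibly on the real vector space $T_xX$.*

(b) *Suppose $y\notin Wx$. A subspace of $T_xX\oplus T_yX$ that is invariant under all $N_\gamma(x)\oplus N_\gamma(y)$, and projects onto both summands, is the whole space.*

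*Proof.* (a) Let $D$ be invariant, let $D^\omega$ be its symplectic orthogonal, and put $\mathfrak h=d\theta_\gamma(D)$. Then $\xi_\gamma\mathfrak h\subset D$, and (2) gives $\xi_\gamma\mathfrak h^\perp\subset D^\omega$. So
$$V_\gamma=(V_\gamma\cap D)+(V_\gamma\cap D^\omega).$$
The $V_\gamma$ span $T_xX$, so $D+D^\omega=T_xX$. The sum is direct by dimension. The resulting projection onto $D$ preserves every $V_\gamma$. By Proposition 6 it is induced by an endomorphism of $\mathfrak g$ commuting with $\mathrm{Ad}\,G$, which is a scalar. Hence $D$ is $0$ or $T_xX$.

(b) By (a), a proper such subspace is the graph of an isomorphism $L$ intertwining the $N_\gamma$. It preserves their images $V_\gamma$, so it is induced by a nonzero equivariant map $\ell$. By irreducibility $\ell$ is invertible.

Conjugation by $\ell$ carries $\mathrm{Ad}\circ x$ to $\mathrm{Ad}\circ y$. By density it is an automorphism of $\mathrm{Ad}\,G=G/Z$, and it lifts to some $\sigma\in\mathrm{Aut}(G)$. Then $y$ and $\sigma\circ x$ differ by an element of $\mathrm{Hom}(\pi,Z)$, so $y\in Wx$. ∎

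## 4. The weak limit

**Proposition 8.** *There exist a curve $\gamma$, a nonzero $u\in\mathfrak t$, Borel sets $A,B\subset X$ of positive measure, and an operator $Q$ in the von Neumann algebra generated by $U_\Lambda$, with the following properties. The set $A$ is invariant under the flow $\Phi^s$ of $\xi_\gamma u$, and:*

1. *$Qf=f$ for every $f\in L^2(B)$.*
2. *If $f\in L^2(X)$ and $Qf=f$, then $1_Af$ is $\Phi$-invariant.*

*Proof.* **Step 1: mapping classes close to the identity.** Let $F\subset\Sigma$ have genus 2 and one boundary component, with base point on $\partial F$. Standard generators identify $\mathrm{Hom}(\pi_1F,G_{\mathbb C})$ with $G_{\mathbb C}^4$. Let $\gamma$ be the commutator of the first two generators. Let $\gamma'$ be another curve bounding a one-holed torus in $F$ and meeting $\gamma$ essentially.

Choose $p\geq 1$ so that $a_0=\tau_\gamma^p$ and $b_0=\tau_{\gamma'}^p$ lie in $\Lambda$. The curves intersect at least twice, so $a_0,b_0$ freely generate a free group [FaM, Theorem 3.14]. Define
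$$a_{n+1}=[a_n,b_n],\qquad b_{n+1}=[a_n,b_n^{-1}],\qquad h_n=a_n.$$
Inductively, $a_n$ and $b_n$ do not commute, so they form a free pair. For $n\ge1$, $h_n$ is a nontrivial element of the commutator subgroup of $\langle a_0,b_0\rangle$. It therefore does not commute with $a_0$, and so it does not fix the unoriented curve $\gamma$.

Use exponential coordinates near the identity of $G_{\mathbb C}^4$, with the maximum of the four Hermitian norms. Write $\mathbb B_s$ for the ball of radius $s$. The twists $a_0,b_0$ act by biholomorphisms fixing the origin. Their derivatives there are the identity, because they act trivially on $H^1(F)$. So for small $\rho>0$, they and their inverses move points of $\mathbb B_{2\rho}$ by at most $\rho/32$.

Suppose that $a^{\pm1},b^{\pm1}$ move points of $\mathbb B_s$ by at most $\varepsilon\le\eta/6$. Put $\tilde a=a-\mathrm{id}$ and $\tilde b=b-\mathrm{id}$. For $z\in\mathbb B_{s-\eta}$ and $w=a^{-1}b^{-1}z$,
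$$[a,b]z-z=\big(\tilde a(bw)-\tilde a(w)\big)-\big(\tilde b(aw)-\tilde b(w)\big).$$
Cauchy's estimate on $\mathbb B_{s-\eta/2}$ bounds this by $4\varepsilon^2/\eta$.

Iterating with $\eta=2^{-n-1}\rho$ shows that $a_n^{\pm1},b_n^{\pm1}$ move points of $\mathbb B_{(1+2^{-n})\rho}$ by at most $4^{-n}\rho/32$. So $h_n\to\mathrm{id}$ uniformly on $\mathbb B_\rho$.

For $0<s\le\rho$, let $R_s\subset X$ consist of the representations whose restriction to $F$ lies in $\mathbb B_s$. This is a nonempty open set. It is invariant under the $T$-action of $\gamma$, which conjugates the first two generators and fixes the others. Put
$$R=R_{\rho/2},\qquad\theta=\theta_\gamma,\qquad\Delta_n=\theta\circ h_n-\theta.$$
Since $h_n$ is supported in $F$, we have $h_nx\to x$ and $\Delta_n(x)\to0$ for every $x\in R$.

**Step 2: two speeds of convergence.** We claim that, after passing to a subsequence, there are integers $m_n\to\infty$ and a set $B=R_s\subset R$ such that
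$$m_n\Delta_n\to0\ \text{ a.e. on }B, \tag{5}$$
$$\text{no subsequence of }m_n\Delta_n\text{ tends to }0\text{ in measure on }R. \tag{6}$$

Let $\chi:G_{\mathbb C}\to\mathbb C^r$ be the vector of fundamental characters, and set
$$\varphi_n(z)=\chi((h_nz)(\gamma))-\chi(z(\gamma)),\qquad z\in G_{\mathbb C}^4.$$
These holomorphic maps tend to $0$ uniformly on $\mathbb B_\rho$, so we may assume $|\varphi_n|\le1$ there.

They are not identically zero. The distinct curves $\gamma$ and $h_n^{-1}\gamma$ have different lengths in some hyperbolic metric. Lift its holonomy on $F$ to $SL_2(\mathbb R)$ and compose with a root homomorphism $SL_2(\mathbb C)\to G_{\mathbb C}$. The two curves then have different adjoint spectral radii, so $\varphi_n\ne0$ at this point.

Let $d_n<\infty$ be the order of vanishing of $\varphi_n$ at the origin. The Schwarz lemma gives
$$|\varphi_n(z)|\le(|z|/\rho)^{d_n}\qquad(z\in\mathbb B_\rho). \tag{7}$$

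For a lower bound, use on each factor $G_{\mathbb C}$ the Chevalley coordinates
$$\prod_{\alpha<0}\exp(v_\alpha e_\alpha)\ \prod_{i=1}^r\alpha_i^\vee(1+s_i)\ \prod_{\alpha>0}\exp(v_\alpha e_\alpha),$$
where the $e_\alpha$ belong to a Chevalley basis. In a basis of an admissible lattice of any representation [St], this element and its inverse have entries in $\mathbb Z[[v_\alpha,s_i]]$. So $\varphi_n$ has integer Taylor coefficients in these coordinates, and one of degree $d_n$ is nonzero. Cauchy's inequality on a fixed small polydisc gives $c\in(0,1)$, independent of $n$, with
$$\sup_{\mathbb B_{\rho/2}}|\varphi_n|\ge c^{d_n}. \tag{8}$$
In particular, $d_n\to\infty$.

The functions $\psi_n=d_n^{-1}\log|\varphi_n|$ are plurisubharmonic and nonpositive on $\mathbb B_\rho$. By (8) and the compactness theorem for subharmonic functions [Hö, §3.2], they are bounded in $L^1_{\rm loc}$.

Suppose that $|\varphi_n|^{1/d_n}\to0$ in measure on $R$. By Egorov's theorem and Lemma 1, there are indices $n_j$ and a set $E\subset\mathbb B_{\rho/2}\cap\mathfrak g^4$ of positive real Lebesgue measure with $\psi_{n_j}\le-2^j$ on $E$. Then $\sum_j2^{-j}\psi_{n_j}$ is a locally integrable plurisubharmonic function equal to $-\infty$ on $E$. This is impossible, because a subset of $\mathbb R^N$ of positive measure is not pluripolar in $\mathbb C^N$.

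Hence there are $\varepsilon\in(0,1)$ and a subsequence along which
$$\mu\{x\in R:\ |\varphi_n(x)|\ge\varepsilon^{d_n}\}\ge\varepsilon.$$
Take $m_n=\lceil\varepsilon^{-d_n}\rceil$ and $B=R_{\varepsilon\rho/2}$.

The map $\chi\circ\exp$ is Lipschitz on the alcove, so $|\varphi_n|\le C|\Delta_n|$. This gives (6). It is also an immersion on the open alcove. So for $x\in B\cap X_\gamma$ and large $n$ we have $|\Delta_n(x)|\le C(x)|\varphi_n(x)|$. By (7), $m_n|\varphi_n|\le2^{1-d_n}$ on $B$. This gives (5).

**Step 3: computing the limit.** With $\tau=\tau_\gamma^p$, define contractions
$$Q_nf=\frac1{m_n}\sum_{j=1}^{m_n}f\circ\tau^{-j}\circ h_n\circ\tau^j.$$
Pass to a subsequence converging weakly to an operator $Q$.

Write characters of $T$ as $\exp v\mapsto e^{ik(v)}$, and decompose $L^2(X)=\bigoplus_kL^2_k$ under the $T$-action of $\gamma$. For $f\in L^2_k$, (1) gives $f\circ\tau=e^{ipk(\theta)}f$. Put $K_n(s)=m_n^{-1}\sum_{j=1}^{m_n}e^{ipjs}$. For $f\in L^2_k$ and $f'\in L^2_l$, a change of variables gives
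$$\langle Q_nf,f'\rangle=\int (f\circ h_n)\,\overline{f'}\;K_n\big((l-k)(\theta)-k(\Delta_n)\big)\,d\mu. \tag{9}$$

Let $f'$ be supported in $R$. Approximation by continuous functions shows that $f\circ h_n\to f$ in $L^2(R)$. If $k\ne l$, then $p(l-k)(\theta)\notin2\pi\mathbb Z$ a.e., so (9) tends to $0$.

For the terms with $k=l$, pass to a further subsequence so that every $K_n(-k(\Delta_n))$ has a weak-* limit in $L^\infty(R)$. Let $q_k$ be the $T$-average of this limit. For every $f=\sum_k f_k$ we obtain
$$Qf=\sum_kq_kf_k\quad\text{on }R. \tag{10}$$

By (5), every $q_k$ equals $1$ on $B$. So if $f\in L^2(B)$, then $1_RQf=f$. Since $\|Q\|\le1$, this forces $Qf=f$. That proves assertion 1.

Let $A_k=\{x\in R:q_k(x)=1\}$. This set is $T$-invariant, so
$$\int_{A_k}K_n(-k(\Delta_n))\,d\mu\to\mu(A_k).$$
Since $|K_n|\le1$, it follows that $K_n(-k(\Delta_n))\to1$ in measure on $A_k$.

If $s_n\to0$ and $m_ns_n\to s\in[-\infty,\infty]$, then $K_n(s_n)\to\int_0^1e^{ipst}dt$, read as $0$ for infinite $s$. This limit equals $1$ only when $s=0$. Consequently $m_nk(\Delta_n)\to0$ in measure on $A_k$.

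Suppose the set $\{k:x\in A_k\}$ spanned $\mathfrak t^*$ for a.e. $x\in R$. Then $R$ would be covered, up to a null set, by countably many sets on each of which $m_n\Delta_n\to0$ in measure. This contradicts (6).

There are only countably many rational subspaces of $\mathfrak t^*$. So there are a $T$-invariant set $A\subset R$ of positive measure and a nonzero $u\in\mathfrak t$ such that $A\cap A_k=\varnothing$ whenever $k(u)\ne0$.

If $Qf=f$, then (10) shows that $f_k$ vanishes on $R\smallsetminus A_k$. So $1_Af$ has only Fourier modes with $k(u)=0$. That proves assertion 2. ∎

## 5. An intertwiner is constant on a rectangle

Let $P_0$ be the orthogonal projection onto the constants.

**Proposition 9.** *If a bounded operator $S$ on $L^2(X)$ commutes with $\Lambda$, there are $c\in\mathbb C$ and Borel sets $A_0,B_0$ of positive measure with*
$$1_{A_0}(S-cP_0)1_{B_0}=0.$$

*Proof.* Use the objects of Proposition 8. The operator $S$ commutes with $Q$, so $1_ASf$ is $\Phi$-invariant for every $f\in L^2(B)$.

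The analytic vector field $\xi=\xi_\gamma u$ is nonzero a.e., because its Hamiltonian $\langle u,\theta_\gamma\rangle$ has an absolutely continuous law. Define
$$D(x,y)=\operatorname{span}\{(h_*\xi)(x):\ h\in\Lambda,\ (x,y)\in hA\times hB\}.$$
This field is measurable, equivariant, and nonzero a.e. on $A\times B$. By Lemma 3 and Corollary 7(a), it equals $T_xX$ a.e. on $A\times B$.

Let $d=\dim X$. Since $\Lambda$ is countable, there are $k_1,\dots,k_d\in\Lambda$ and sets of positive measure
$$A'\subset\bigcap_ik_iA,\qquad B_0=\bigcap_ik_iB,$$
such that the fields $(k_i)_*\xi$ form a basis at each point of $A'$. Let $\Phi_i$ be their flows. For $f\in L^2(B_0)$ and $s\in\mathbb R$,
$$(Sf)\circ\Phi_i^s=Sf\quad\text{a.e. on }A'. \tag{11}$$

For $s\in\mathbb R^d$, put $\Psi(x,s)=\Phi_d^{s_d}\cdots\Phi_1^{s_1}x$. Choose $x_0\in A'$ in the support of $\mu|_{A'}$. The map $(x,s)\mapsto(x,\Psi(x,s))$ is a diffeomorphism on a neighbourhood of $(x_0,0)$.

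Let $\Omega$ be the set of $(x,s)$ in this neighbourhood for which $x$ and all the points $\Phi_j^{s_j}\cdots\Phi_1^{s_1}x$ lie in $A'$. The flows preserve $\mu$ and are strongly continuous on $L^2$, so $\Omega$ has positive measure. By (11), each $f\in L^2(B_0)$ satisfies $Sf(\Psi(x,s))=Sf(x)$ a.e. on $\Omega$.

Apply Fubini's theorem to a countable dense set of such $f$. It gives one set $A_0$ of positive measure on which $Sf$ is a.e. constant for every $f\in L^2(B_0)$. Thus $1_{A_0}S1_{B_0}$ has rank at most one, so it has an $L^2$ kernel.

For $h\in\Lambda$, the operator $1_{hA_0}S1_{hB_0}$ has the translated kernel. These kernels agree a.e. on overlaps, since overlaps are rectangles and kernels are unique. They therefore define a $\Lambda$-invariant measurable function on $\bigcup_h(hA_0\times hB_0)$. By Lemma 2, it is a constant $c$. ∎

## 6. Orbits of pairs

Ergodicity on $X\times X$ is not enough to finish, because an operator can be supported on a null set such as a graph. We need exceptional sets that are null in each variable separately.

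**Proposition 10.** *Let $A,B\subset X$ be Borel sets of positive measure, and put $O=\bigcup_{h\in\Lambda}hA\times hB$. There is a conull Borel set $X_*\subset X$ such that $O$ contains*
$$\mathcal Y=\{(x,y)\in X_*\times X_*:\ y\notin Wx\}.$$

*Proof.* **Step 1: averaging along twists.** For each curve fix $p_\gamma\ge1$ with $\sigma_\gamma=\tau_\gamma^{p_\gamma}\in\Lambda$. Let $m_{\gamma,x}$ be the Haar probability measure on the $T$-orbit of $x$. Fix a countable dense set $\mathcal F\subset C(\bar X,[0,1])$.

The $\sigma_\gamma$-invariant functions are exactly the $T$-invariant ones, as in Lemma 2. By Birkhoff's theorem there is a conull Borel set $X_0$ of generic points on which
$$\frac1n\sum_{j=1}^nf(\sigma_\gamma^jx)\to\int f\,dm_{\gamma,x} \tag{12}$$
for all $\gamma$ and all $f=|1_C-\phi|$, where $\phi\in\mathcal F$ and $C$ is a $\Lambda$-translate of $A$ or $B$. Define
$$X_{j+1}=\{x\in X_j:\ m_{\gamma,x}(X_j)=1\text{ for all }\gamma\},\qquad X_*=\bigcap_jX_j.$$
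Then $X_*$ is conull, and $m_{\gamma,x}(X_*)=1$ for every $x\in X_*$.

For $z=(x,y)\in\mathcal Y$, let $J_\gamma(z)\le T\times T$ be the closed subgroup generated by
$$(\exp p_\gamma\theta_\gamma(x),\ \exp p_\gamma\theta_\gamma(y)).$$
By genericity it projects onto both factors. Let $\nu_{\gamma,z}$ be the Haar probability measure on $J_\gamma(z)\cdot z$. Its marginals are $m_{\gamma,x}$ and $m_{\gamma,y}$.

By (1), every $\sigma_\gamma$-orbit in $J_\gamma(z)\cdot z$ is equidistributed for $\nu_{\gamma,z}$, and so has $z$ in its closure. Hence $J_\gamma(z)\cdot z$ avoids the closed invariant set $\{y\in Wx\}$. It follows that $\nu_{\gamma,z}(\mathcal Y)=1$.

**Step 2: if $z\in\mathcal Y\smallsetminus O$, then $\nu_{\gamma,z}(O)=0$.** Fix $h\in\Lambda$. For $\phi,\psi\in\mathcal F$, put
$$\varepsilon=\|1_{hA}-\phi\|_{L^1(m_{\gamma,x})}+\|1_{hB}-\psi\|_{L^1(m_{\gamma,y})}.$$
The orbit of $z$ avoids $hA\times hB$. So equidistribution and (12) give $\int\phi\otimes\psi\,d\nu_{\gamma,z}\le\varepsilon$. Hence $\nu_{\gamma,z}(hA\times hB)\le2\varepsilon$, and $\varepsilon$ can be made arbitrarily small.

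**Step 3: increasing the dimension.** Suppose $z_0\in\mathcal Y\smallsetminus O$. Call a measure *reachable* if it is obtained from the point mass at $z_0$ by finitely many operations
$$\nu\mapsto\int\nu_{\gamma,z}\,d\nu(z).$$
By Steps 1 and 2, every reachable measure is concentrated on $\mathcal Y\smallsetminus O$. This set is null for $\mu\otimes\mu$, by Lemma 2.

Choose an analytic submanifold $M\subset X\times X$, not necessarily closed, of largest possible dimension with the following property: some reachable $\nu$ dominates a nonzero measure $\lambda$ that is absolutely continuous with respect to volume on $M$. Dimension zero is allowed, so $M$ exists.

Write $\theta_\gamma$ and $\xi_\gamma$ also for the product objects on $X\times X$, and let $\mathfrak j_\gamma(z)$ be the Lie algebra of $J_\gamma(z)$. We claim that for $\lambda$-a.e. $z$ and all $\gamma$,
$$d\theta_\gamma(T_zM)\subset\mathfrak j_\gamma(z),\qquad \xi_\gamma(\mathfrak j_\gamma(z))\subset T_zM. \tag{13}$$
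The torus $T\times T$ has countably many closed subgroups. So it suffices to work on the set $E\subset M$ where $J_\gamma(z)$ equals a fixed subgroup $J$, with Lie algebra $\mathfrak j$.

The map $\exp(p_\gamma\theta_\gamma)$ is constant modulo $J$ on $E$. Its derivative modulo $\mathfrak j$ therefore vanishes at the density points of $E$ in $M$. This gives the first inclusion.

For the second, consider the analytic action map
$$J\times\big(M\cap(X_\gamma\times X_\gamma)\big)\to X\times X.$$
Its rank at $(t,z)$ is $\dim(T_zM+\xi_\gamma\mathfrak j)$, which is locally constant off a null set of $z$. Suppose this rank exceeded $\dim M$ on a subset of $E$ of positive $\lambda$-measure. By the constant rank theorem, some open set of positive $(\mathrm{Haar}\otimes\lambda|_E)$-measure would map submersively onto an analytic submanifold of larger dimension. The image measure would be nonzero, absolutely continuous on that submanifold, and dominated by $\int\nu_{\gamma,z}\,d\nu(z)$. This contradicts maximality, and proves (13).

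Take $z=(x,y)\in\mathcal Y\cap M$ satisfying (13). Then $T_zM$ is invariant under every $N_\gamma(x)\oplus N_\gamma(y)$. Each $\mathfrak j_\gamma(z)$ projects onto both copies of $\mathfrak t$, so the two projections of $T_zM$ contain all the $V_\gamma$ and are onto. By Corollary 7(b), $M$ has full dimension.

So $\lambda$ is a nonzero measure, absolutely continuous with respect to $\mu\otimes\mu$, and concentrated on a null set. This is a contradiction. ∎

## 7. The commutant and the decomposition

**Proof of Theorem A.** Let $S$ commute with $\Lambda$ on $L^2_0(X)$, and extend it by zero on the constants. Take $c,A_0,B_0$ from Proposition 9 and put $S'=S-cP_0$. Then
$$1_{hA_0}S'1_{hB_0}=0\qquad(h\in\Lambda).$$
Apply Proposition 10 to $A_0,B_0$. If $C$ is a $W$-invariant Borel set, the rectangles $hA_0\times hB_0$ cover $(C\cap X_*)\times(X_*\smallsetminus C)$.

We now use a standard compactness argument (compare [EKS]). By Lusin's theorem, choose compact sets $K\subset C\cap X_*$ and $K'\subset X_*\smallsetminus C$, omitting arbitrarily small measure, on which all the functions $1_{hA_0}$ and $1_{hB_0}$ are continuous. The rectangles are relatively open in $K\times K'$, so finitely many cover it. Partitioning $K$ and $K'$ by the sides of these rectangles gives $1_KS'1_{K'}=0$.

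In the limit, $1_CS'1_{X\smallsetminus C}=0$. The same holds with $C$ replaced by its complement. Hence $S'$ commutes with $L^\infty(X)^W$.

Since $W$ acts essentially freely, $L^2(X)\cong L^2(X/W)\otimes\ell^2(W)$. The commutant of $L^\infty(X)^W$ is $L^\infty(X/W)\otimes\mathrm{End}\,\ell^2(W)$. Equivalently, there is a unique expression
$$S'=\sum_{w\in W}c_wU_w,\qquad c_w\in L^\infty(X).$$
The kernel of the action of $\Lambda$ on $\mathrm{Hom}(\pi,Z)$ is twist-rich and commutes with $W$. By uniqueness it fixes every $c_w$. By Lemma 2, every $c_w$ is constant.

Thus $S$ is the restriction to $L^2_0(X)$ of an element of $\mathbb C[W]$. The tensor decomposition shows that $\mathbb C[W]$ acts faithfully on $L^2_0(X)$. So an element of $\mathbb C[W]$ commutes with $\Lambda$ exactly when it is $\Lambda$-invariant. ∎

**Proof of Corollary B.** Fourier transform on $\mathrm{Hom}(\pi,Z)$ identifies $\mathbb C[W]^\Gamma$ with the crossed product $\mathbb C^{\mathcal O}\rtimes\mathrm{Out}(G)$. Its simple modules are induced from the pairs $(o,\varrho)$, taken up to conjugacy, and their multiplicity spaces are the $\mathcal H_{o,\varrho}$. These are nonzero by faithfulness. They are irreducible and pairwise inequivalent because the algebra is the full commutant.

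For the table, suppose $Z\cong\mathbb Z/n$. An element of order $d$ in $(\mathbb Z/n)^{2g}$ is $n/d$ times the reduction of a primitive integer vector, and $Sp(2g,\mathbb Z)$ is transitive on primitive vectors. So $\mathcal O$ is the set of divisors of $n$. In these cases $\mathrm{Out}(G)$ has order at most 2, and it fixes every orbit. ∎

## 8. Invariant forms and differential operators

**Lemma 11.** *For a.e. $x$, the Lie algebra $\mathfrak l$ generated by the $N_\gamma(x)$ is $\mathfrak{sp}(T_xX)$.*

*Proof.* We first find a rank-one element of $\mathfrak l$. Let $\gamma=c_1$ and $\delta=c_2$. Conjugate so that the holonomy of $\gamma$ is $\exp\theta_\gamma(x)$, and let $b$ be the holonomy of $\delta$. By (3),
$$N_{\tau_\gamma^{-n}\delta}(x)=(1-nN_\gamma)\,(dt_n)^{-1}N_\delta(t_nx)\,dt_n\,(1+nN_\gamma).$$
Let $t\in T$ satisfy $tx\in X_\delta$. Divide by $n^2$ and let $t_n\to t$ along a subsequence. We get
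$$\xi_\gamma\circ K_t\circ d\theta_\gamma\in\mathfrak l,\qquad K_t=-(d\theta_\gamma\circ N_\delta\circ\xi_\gamma)(tx)\in\mathrm{End}\,\mathfrak t.$$

The curves cross once, so the intersection pairing of cycles on them is, up to sign, the inner product of their coefficients at the crossing. By (2), $\langle K_tu,u\rangle$ is therefore the squared length of the projection of $u$ to $\mathfrak g^{tb}$, up to the convention $t\leftrightarrow t^{-1}$. So $1-K_t$ represents the quadratic form $u\mapsto\operatorname{dist}(u,\mathfrak g^{tb})^2$.

For a.e. $b$, these forms span all quadratic forms on $\mathfrak t$. Spanning by finitely many fixed $t$ is a Zariski open condition on $b$, so one example suffices. Take $b=\exp sY$ with all $Y_\alpha\ne0$. For regular $t$, first-order perturbation gives
$$\operatorname{dist}(u,\mathfrak g^{tb})^2=2s^2\sum_{\alpha>0}\frac{|Y_\alpha|^2\,|\alpha(u)|^2}{|1-t^\alpha|^2}+O(s^3).$$
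The functions $|1-t^\alpha|^{-2}$ blow up along different hypersurfaces through the identity, so they are linearly independent.

It remains to see that the squares of the roots span all quadratic forms. A symmetric bilinear form vanishing on every pair $(\alpha,\alpha)$ vanishes on every pair of simple roots. This follows by induction on their distance in the Dynkin diagram, since the sum of the simple roots along a path is a root. So any small $s\neq0$ gives an example.

By Lemma 1, for a.e. $x$ the algebra $\mathfrak l$ contains $\xi_\gamma\circ K\circ d\theta_\gamma$ for every symmetric $K$. Under the identification $\mathfrak{sp}(T_xX)=\mathrm{Sym}^2T_xX$, it therefore contains some $v^2\ne0$.

Let $\mathsf L$ be the connected group with Lie algebra $\mathfrak l$. By Corollary 7(a), the orbit $\mathsf Lv$ spans $T_xX$. So the analytic function $\omega(av,a'v)$ on $\mathsf L\times\mathsf L$ is nonzero on a dense set. On that set, the bracket $[(av)^2,(a'v)^2]$ is a nonzero multiple of $(av)(a'v)$. By continuity all these products lie in $\mathfrak l$, and they span $\mathrm{Sym}^2T_xX$. ∎

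**Proof of Theorem C.** By Lemmas 3 and 11, an invariant measurable tensor field is fixed by $Sp(T_xX)$ at a.e. $x$.

The $Sp$-invariant exterior forms are the polynomials in $\omega_x$. So an invariant form is $\sum_j f_j\omega^j$ with invariant measurable functions $f_j$. These are constant by ergodicity.

If an invariant differential operator has order $m\ge1$, its principal symbol is a nonzero invariant smooth section of $\mathrm{Sym}^mTX\otimes\mathbb C$. But $Sp(T_xX)$ has no nonzero invariant vector in that space. So the operator has order zero. It is multiplication by an invariant function, and hence a scalar. ∎
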